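# Efficient learning of hidden state LTI state space models without stability or conditioning assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the identification of a Gaussian linear time invariant (LTI) model with a hidden state of unknown dimension $d$ from one trajectory of $m$ observed signals. The only assumption on the parameters is that the observation noise is nondegenerate. The dynamics may have unit roots, Jordan blocks or explosive modes, and may be arbitrarily ill conditioned.

We give a polynomial time algorithm that returns a model of order at most $d$. From $N$ samples it estimates the minimum phase spectral factor of the system with squared relative error $\tilde O((d+m)m/N)$, over any horizon $T\le N/\mathrm{poly}(d,m,\log N)$. All constants are absolute, and the rate is minimax up to logarithms.

For non-explosive systems this is proper learning in total variation. It also shows that a single estimator attains the two-point lower bound for every functional of every such system, at a polynomial cost in sample size. For explosive systems it recovers the frequency response from a single open-loop trajectory.

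## 1. Introduction

Filtering, forecasting and controller design start from a state space model, which in practice is fitted to recorded inputs and outputs. When the state is hidden, maximizing the likelihood is a nonconvex problem. The usual tractable substitutes estimate a Hankel matrix and factor it.

The non-asymptotic theory of these methods has grown quickly [23] and now covers systems of unknown order [5, 19, 25]. Its guarantees involve a stability margin, a system norm, a condition number or a smallest Hankel singular value. These quantities can be exponentially unfavourable in the order, and some are degenerate already for an integrator. Djehiche and Mazhar [5] observed that the true effect of the dimension and of the dynamics on the error was not known.

We show that none of these quantities is needed when the error is measured relative to the system itself. The error is then governed by the number of parameters alone, and the optimal rate is attained, up to logarithms, in polynomial time.

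### 1.1. Problem statement and preliminaries

We observe $\zeta_0,\dots,\zeta_{N-1}\in\mathbb R^m$, where

$$x_{t+1}=Ax_t+B\nu_t,\qquad \zeta_t=Cx_t+D\nu_t. \tag{1.1}$$

The state $x_t\in\mathbb R^d$ is hidden, and the $\nu_t$ are independent standard Gaussian vectors. The initial state is independent of them and otherwise arbitrary. The matrices and $d$ are unknown.

**Assumption 1.1.** $DD^*\succ0$.

The input/output model of [5],

$$x_{t+1}=A_0x_t+B_0u_t+w_t,\qquad y_t=C_0x_t+v_t, \tag{1.2}$$

is the case $\zeta_t=(u_t,y_t)\in\mathbb R^{r+p}$. Here $u,w,v$ are independent Gaussian white noises with variances $\sigma_u^2>0$, $\sigma_w^2$ and $\sigma_v^2>0$. Model (1.1) also covers vector ARMA processes and linear feedback loops.

Put $V(z)=D+zC(I-zA)^{-1}B$. The *spectrum* $\mathcal S(z)=V(z)V(1/z)^\top$ is a rational function, defined whatever the eigenvalues of $A$. The next lemma collects classical realization theory and is proved in Appendix C.

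**Lemma 1.1.** *There is a unique rational $m\times m$ function $\Phi$ such that $\Phi\Phi^*=\mathcal S$ on the unit circle, $\Phi^{\pm1}$ are analytic in the open unit disc, and $\Phi(0)$ is lower triangular with positive diagonal. It has a realization $\Phi=D_\sharp+zC_\sharp(I-zA_\sharp)^{-1}K$ of dimension at most $d$ in which $A_\sharp$ and $\bar A=A_\sharp-KD_\sharp^{-1}C_\sharp$ have spectral radius at most $1$.*

*Let $(A_u,C_u)$ be the part of $(A,C)$ belonging to the eigenvalues of modulus greater than $1$. For each $t_0$, on an enlarged probability space,*

$$\hat x_{t+1}=A_\sharp\hat x_t+Ke_t,\qquad \zeta_t=C_\sharp\hat x_t+D_\sharp e_t+C_uA_u^t\chi\qquad(t\ge t_0). \tag{1.3}$$

*Here $(e_t)_{t\ge t_0}$ is standard Gaussian white noise independent of $(\zeta_t)_{t<t_0}$. The random vectors $\hat x_{t_0}$ and $\chi$ may depend on $e$.*

We call the McMillan degree $d_0=\deg\Phi\le d$ the *order*. If the spectral radius satisfies $\rho(A)\le1$, then $\Phi$ is the innovation model of the steady state Kalman filter. For (1.2), with any $A_0$, it determines the transfer function $G=zC_0(I-zA_0)^{-1}B_0=\mathcal S_{21}\mathcal S_{11}^{-1}$.

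Given a horizon $T\ge1$, we measure the error of a causal filter $\hat\Phi$ by

$$\mathcal L_T(\hat\Phi,\Phi)=\sum_{k\ge0}e^{-2k/T}|F_k|_{S_2}^2,\qquad F=\hat\Phi^{-1}\Phi-I=\sum_{k\ge 0}F_kz^k. \tag{1.4}$$

Let $\mathcal T_j(F)$ be the lower triangular block Toeplitz matrix of $F_0,\dots,F_{j-1}$, and let $\mathbb P^T_\Phi=\mathcal N(0,\mathcal T_T(\Phi)\mathcal T_T(\Phi)^*)$. When $\rho(A)\le1$, this is the law of $T$ observations of (1.1) started from the steady state error distribution of the Kalman filter. Write $\mathrm{KL}_T(\Phi,\hat\Phi)=\mathrm{KL}(\mathbb P^T_\Phi\,\|\,\mathbb P^T_{\hat\Phi})$. Then

$$2\,\mathrm{KL}_T(\Phi,\hat\Phi)=|\mathcal T_T(F)|_{S_2}^2+2T\big(\operatorname{tr}F_0-\log|\det(I+F_0)|\big). \tag{1.5}$$

In particular $\mathrm{KL}_T\le5T\mathcal L_T$ whenever $\mathcal L_T\le1/4$.

Our aim is to compute a model of order at most $d_0$ with small loss.

#### Frequently used notation

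We put $q=d+m$ and $\Lambda=\log(N/\delta)$, where $\delta\in(0,e^{-1})$. The letter $c$ and the symbol $\lesssim$ refer to absolute constants. The Schatten norms are $|\cdot|_{S_p}$, and $\int$ is the mean over the unit circle.

A filter $F=\sum F_kz^k$ acts on sequences by convolution. It is *causal* if only powers $k\ge0$ occur, and *anticausal* if only powers $k\le0$ occur. We write $\|F\|_2^2=\sum|F_k|_{S_2}^2$ and $\|F\|_\infty=\sup_{|z|=1}|F(z)|_{S_\infty}$.

A square summable sequence $\phi$ is identified with $\sum\phi_tz^t$. Those supported on $t\le0$ form the space $\mathbb H^-$, and $\Pi_+$ is the restriction to $t\ge1$. The Hankel operator of $F$ is $\Gamma_F=\Pi_+F|_{\mathbb H^-}$.

The vector $\zeta_t^{(j)}$ stacks $\zeta_t,\dots,\zeta_{t+j-1}$. By (1.3),

$$\zeta_t^{(j)}-\mathcal T_j(\Phi)e_t^{(j)}\in\operatorname{range}\mathcal O_j, \tag{1.6}$$

where $\mathcal O_j$ is the $j$-step observability matrix of $([C_\sharp\ C_u],A_\sharp\oplus A_u)$. It has at most $2d$ columns.

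### 1.2. Related literature

- *The context of stable systems.* Oymak and Ozay [13] analyse least squares followed by the Ho-Kalman algorithm, and He et al. [7] treat weighted subspace methods. Unknown order is handled in [5, 19, 25]. For the first $T$ Markov parameters, the leading term of the squared error bound in [5] is $\phi^2dT(m+\log(T/\delta))/N$, where $\phi$ is a sum of $\mathcal H_\infty$ norms. The realization guarantees in these works depend on Hankel singular values.

- *The context of long memory.* Lee [9] applies the SVD at dyadic scales and obtains the squared error $\tilde O(dm/N)$ for stable systems without process noise. That estimate is a long impulse response rather than a model of order $d$. He leaves open marginal stability and sharp rates under process noise. Ostrovskii [12] obtains a near-optimal rate for denoising solutions of an unknown linear recurrence in white noise.

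- *The context of marginal stability.* Simchowitz, Boczar and Recht [20] prove bounds that depend on the phases and Jordan blocks of $A$. Bakshi, Liu, Moitra and Yau [2] learn the parameters in polynomial time when the observability and controllability matrices are well conditioned. They also show that parameter recovery needs such a condition. Their noise assumptions are weaker than ours. Online prediction methods [14, 15, 16] allow long memory under various spectral hypotheses, but do not return a realization.

- *The context of explosive systems.* Even with an observed state, least squares can be inconsistent [18]. With a hidden state, the guarantees of [26] use many independent trajectories.

### 1.3. Main contributions

Throughout, we assume

$$N\ge c_0\,T\,(q\Lambda)^{12}, \tag{1.7}$$

where the absolute constant $c_0$ is chosen after all the others.

In Theorem 2.6 we show that, for every system (1.1), Algorithm 1 returns with probability $1-\delta$ a model such that

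$$\deg\hat\Phi\le d_0,\qquad \mathcal L_T(\hat\Phi,\Phi)\lesssim\eta^2:=\frac{(d+m)\,m\,\Lambda^3}{N}.$$

Its only inputs are the data, $T$ and $\delta$. Neither the bound nor (1.7) depends on the system matrices or on $x_0$, even logarithmically. Theorem 2.7 shows that the rate is optimal up to $\Lambda^3$.

Corollary 2.1 gives optimality at each non-explosive system and for each functional, including the order. Corollary 2.2 treats the transfer function of (1.2). It covers process noise and marginal stability, the two cases left open in [9], as well as explosive systems.

Several ingredients are borrowed. The low rank structure (1.6) underlies all subspace methods [24], and dyadic scales appear in [9]. Filters that annihilate the state are used in [2, 20]. Frequency weighted Hankel norm approximation is due to Latham and Anderson [8], and its extension to monotone time weights to Treil and Volberg [21].

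## 2. Main results

### 2.1. Algorithmic details

Let $n=\lfloor N/6\rfloor$, and let $\ell$ be the largest power of two not exceeding $(TN^2)^{1/3}$. With absolute constants $c_1,c_2,c_3$ fixed in the proofs, put

$$\varrho=e^{-1/T},\quad \varepsilon_j=c_1\sqrt{\frac{jm\Lambda}N},\quad \xi=\frac{c_3\Lambda}{\sqrt N},\quad \theta=\sqrt{m\Lambda}\,\xi,\quad\gamma=400\theta^2.$$

For the analysis we also set $\kappa=q^2\Lambda$. Condition (1.7) gives

$$\frac{\ell(q\Lambda)^4}N\le c_0^{-1/3},\qquad \frac{T\kappa^2}{\ell^2}\le\frac1N,\qquad \ell\ge100\,T\Lambda. \tag{2.1}$$

Thus $\varepsilon_{2\ell}$, $\sqrt\ell\,\eta$ and $\gamma\ell$ are as small as we wish.

*Covariances.* We use three segments of the trajectory. Let

$$Q_j=\frac1n\sum_{0\le t<n}\zeta_t^{(j)}\zeta_t^{(j)*},\qquad Q'=\frac1n\sum_{4n\le t<5n}\zeta_t^{(2\ell)}\zeta_t^{(2\ell)*}.$$

Let $Q^\circ$ be the residual covariance of the least squares regression of $\zeta_t^{(2\ell)}$ on $\zeta_{t+2n}^{(2\ell)}$, over $0\le t<n$. This regression on the distant future removes the explosive modes.

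*Clipping.* For a symmetric matrix $M$ and an interval $\mathcal I$, the matrix $\operatorname{clip}_{\mathcal I}(M)$ is obtained by moving each eigenvalue to the nearest point of $\mathcal I$. For $Q\succ0$ put

$$\operatorname{clip}_{\mathcal I}(M;Q)=Q^{1/2}\operatorname{clip}_{\mathcal I}(Q^{-1/2}MQ^{-1/2})Q^{1/2}.$$

*Averaging.* If $Y$ has $m\times m$ blocks $Y_{i,i'}$ with $0\le i,i'<2\ell$, put

$$\operatorname{av}_k(Y)=\frac1\ell\sum_{i=\ell}^{2\ell-1}Y_{i,i-k},$$

where blocks with a negative index are zero.

*Time weights.* Let $\mathcal D(\phi)=\sum_t\omega_t|\phi_t|^2$, where $\omega_t=1+|t|$ for $-\ell<t\le0$ and $\omega_t=\ell$ otherwise.

Let $P$ be an orthogonal projection whose range consists of sequences supported in $[1,2\ell)$. For an orthonormal basis $(v_i)$ of the range, put $\tau(z)=\sum_i|v_i(z)|^2$. Then $\int\tau=\operatorname{rank}P$ and $\tau\le2m\ell$. Define

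$$\mathcal B(f)=\int\tau|f|^2+m\mathcal D(f),\qquad \|F\|_P=\sup\{\|PFf\|:\ \operatorname{supp}f\subset(-\ell,0],\ \mathcal B(f)\le1\}.$$

For $f$ with this support, $\sum_t|f_t|\le\sqrt{2\Lambda\mathcal D(f)}$ by Cauchy-Schwarz. Hence

$$\|F\|_P\le\sqrt{2\Lambda/m}\,\|F\|_2. \tag{2.2}$$

We use two classical facts.

- *Spectral factorization* [10]. A real rational function that is bounded and positive definite on the circle equals $\Omega^*\Omega$ there, with $\Omega^{\pm1}$ real, rational, bounded and anticausal. For a trigonometric polynomial, $\Omega$ is a polynomial in $1/z$.
- *Hankel norm approximation* [1, 6]. Suppose that a real finite rank block Hankel operator $\mathcal H$ has exactly $k$ singular values above $1$. Then there is a real $G_1=zC_1(I-zA_1)^{-1}B_1$ of dimension $k$, with $\rho(A_1)<1$, such that $\|\mathcal H-\Gamma_{G_1}\|\le1$. Glover's formulas compute it.

---

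**Algorithm 1.** Multiscale clipping with weighted Hankel norm realization.

**Input:** $(\zeta_t)_{t<N}$, $T$, $\delta$.

1. *Multiscale clipping.* Set $\hat\Sigma_1=Q_1$. For $j=1,2,4,\dots,\ell$ set
$$\hat\Sigma_{2j}=\operatorname{clip}_{[1-2\varepsilon_{2j},\,1+2\varepsilon_{2j}]}(\hat\Sigma_j\oplus\hat\Sigma_j;\,Q_{2j}).$$
Let $\hat\Sigma=\operatorname{clip}_{[1/2,2]}(\hat\Sigma_{2\ell};Q^\circ)$, and let $J$ be the inverse of its lower Cholesky factor. Put $\Psi_1=\sum_{0\le k<2\ell}\varrho^k\operatorname{av}_k(J)z^k$.

2. *Residual correlations.* Put $\tilde E=\sum_{k=1}^\ell\varrho^k\operatorname{av}_k\big(\operatorname{clip}_{[0,c_2]}(JQ'J^*)\big)z^k$.

3. *Error envelope.* Equip $\mathcal G=\Psi_1\mathbb H^-$ with the norm $\mathcal D^{1/2}$. Let $P$ project onto the left singular vectors of $\Pi_+|_{\mathcal G}$ with singular values above $\theta$. Find a polynomial $\Delta$ of degree at most $\ell$ as follows.
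   - Start from $\Delta=0$.
   - While $\|\tilde E-\Delta\|_P>2\xi$, take a unit vector $v\in\operatorname{range}P$ and an $f$ that attain this seminorm. Project $\Delta$, in the norm $\|\cdot\|_2$, onto the half-space $\{\Delta':\langle v,(\tilde E-\Delta')f\rangle\le\xi\}$.

   Put $W=6\Delta^*\Delta+100\xi^2\tau I$.

4. *Order estimation.* Factor $\Psi_1^*(W+\gamma\ell I)\Psi_1=\Omega^*\Omega$, with $\Omega=\sum_{i\ge0}\Omega_iz^{-i}$. Let $\mathbf F$ stack the filters $\sqrt{1-\gamma(\ell-1)}\,\Psi_1$ and $\sqrt\gamma\,z^j\Psi_1$ for $1\le j<\ell$. Let $\hat d$ be the number of singular values of $\mathcal H=\Gamma_{\mathbf F\Omega^{-1}}$ above $1$.

5. *Realization.* Compute the approximant $(A_1,B_1,C_1)$ of $\mathcal H$, and put $B_2=\sum_iA_1^iB_1\Omega_i$. Choose $C_2,D_2$ by least squares so that $\Psi_2=D_2+zC_2(I-zA_1)^{-1}B_2$ minimizes $\|\Psi_2\Psi_1^{-1}-I\|_2$.

**Return:** $\hat\Phi(z)=\Psi_2(z/\varrho)^{-1}$, with the realization
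$$\hat A=\varrho^{-1}(A_1-B_2D_2^{-1}C_2),\quad\hat K=\varrho^{-1}B_2D_2^{-1},\quad\hat C=-D_2^{-1}C_2,\quad\hat D=D_2^{-1}.$$

---

The algorithm aborts if a step is undefined or if the loop exceeds $N$ rounds.

Step 1 produces an accurate whitening filter of high order. Steps 2 and 3 use fresh data to locate its error in frequency and direction. Step 4 keeps only the states that this error cannot explain.

All computations are finite dimensional. The operator $\mathcal H$ has finitely many nonzero entries. In Step 3, factor $\Psi_1^*\Psi_1=\Omega_\circ^*\Omega_\circ$ and write $\phi=\Psi_1\Omega_\circ^{-1}g$ with $g\in\mathbb H^-$. Then $\Pi_+\phi$ and $\mathcal D(\phi)-\ell\|g\|^2$ depend only on $(g_t)_{t>-3\ell}$.

The algorithm therefore uses $\mathrm{poly}(N)$ arithmetic operations and standard matrix decompositions of size $\mathrm{poly}(N)$. We work in exact real arithmetic and do not analyse rounding.

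### 2.2. Probabilistic results

The three results of this section are proved in Appendix A. The first is a version of [5, Theorem 2.1]; see also [9].

**Theorem 2.1.** *Let $(e_t)$ be standard Gaussian white noise in $\mathbb R^k$. Let $j\le n'$, $s\ge1$ and $x=j(k+\log j+s)/n'$. With probability at least $1-e^{-s}$,*
$$\Big|\frac1{n'}\sum_{0\le t<n'}e_t^{(j)}e_t^{(j)*}-I\Big|_{S_\infty}\lesssim\sqrt x+x.$$

The covariances of the data need not concentrate, and the next result takes the place of concentration. Write $\mathcal T=\mathcal T_{2\ell}(\Phi)$ and $\bar Q^\circ=\mathcal T^{-1}Q^\circ\mathcal T^{-*}$. Identify a row polynomial $v$ of degree less than $2\ell$ with the row $(v_{2\ell-1},\dots,v_0)$.

**Theorem 2.2.** *With probability at least $1-\delta/4$, the following hold.*

1. *For all such $v$, we have $\sum_{k\ge0}e^{-2k/\ell}|(v\Phi)_k|^2\lesssim vQ^\circ v^*$. In particular $\bar Q^\circ\succeq cI$, and $Q_j\succ0$ for $j\le2\ell$.*
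2. *$\bar Q^\circ=R^\circ+L^\circ$, where $|R^\circ-I|_{S_\infty}\le1/8$ and $\operatorname{rank}L^\circ\le8d$.*
3. *The Schur complement obtained by eliminating the first $2dm$ coordinates of $\bar Q^\circ$ has norm at most $N^{cq}$.*

We describe the error of Step 1 by

$$X=J\mathcal T-I,\qquad E(z)=\Psi_1(z)\Phi(\varrho z)-I,\qquad E^\flat=\sum_{k=0}^{\ell}E_kz^k.$$

The matrix $I+X$ is lower triangular with positive diagonal. If $J^{(i)}=\sum_{k\le i}J_{i,i-k}z^k$, then $(J\mathcal T)_{i,i-k}=(J^{(i)}\Phi)_k$ for $k\le i$. Therefore

$$E_k=\varrho^k\operatorname{av}_k(X)\qquad(0\le k\le\ell). \tag{2.3}$$

**Theorem 2.3.** *Condition on $(\zeta_t)_{t<4n}$, which determines $X$ and $P$. Suppose that*

$$|X|_{S_\infty}\lesssim1,\qquad|X|_{S_2}^2\lesssim\kappa. \tag{2.4}$$

*Then, for suitable $c_2$ and $c_3$, we have $\|\tilde E-E^\flat\|_P\le\xi$ with probability at least $1-\delta/2$.*

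### 2.3. Estimation guarantees for multiscale clipping

**Theorem 2.4.** *With probability at least $1-\delta/2$, the bounds (2.4) hold and*

$$\|E^\flat\|_2\lesssim\eta,\qquad\sum_{k>\ell}|E_k|_{S_2}\le N^{-2}. \tag{2.5}$$

The idea is that doubling a window introduces only $O(d)$ new directions in its covariance. Clipping corrects these directions without importing sampling noise from the others. The state may be arbitrarily large, because it enters only through a rank.

*Proof.* Use (1.3) with $t_0=0$, and work on the event of Theorem 2.2. By Theorem 2.1, for a suitable $c_1$, we may also assume that the sample covariance of $(e_t^{(j)})_{t<n}$ is within $\varepsilon_j$ of $I$ for all dyadic $j\le2\ell$.

*The recursion.* Let $\Sigma_j=\mathcal T_j(\Phi)\mathcal T_j(\Phi)^*$ and $\mathcal V_j=\ker\mathcal O_j^*$, a space of codimension at most $2d$. By (1.6),

$$(1-\varepsilon_j)\Sigma_j\preceq Q_j\preceq(1+\varepsilon_j)\Sigma_j\quad\text{as quadratic forms on }\mathcal V_j.$$

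We have $\mathcal V_j\oplus\mathcal V_j\subset\mathcal V_{2j}$. The columns of the lower left block of $\mathcal T_{2j}(\Phi)$ lie in the range of $\mathcal O_j$. Hence the forms $\Sigma_{2j}$ and $\Sigma_j\oplus\Sigma_j$ agree on $\mathcal V_j\oplus\mathcal V_j$.

Let $\alpha_j$ be the Hilbert-Schmidt norm of the form $\hat\Sigma_j-\Sigma_j$ on $\mathcal V_j$, for the inner product $\Sigma_j$. Then $\alpha_1\le\sqrt m\,\varepsilon_1$.

Put $\varepsilon=\varepsilon_{2j}$ and use coordinates orthonormal for $Q_{2j}$. Let $Y$ represent $\Sigma_{2j}$ on $\mathcal V_{2j}$ and equal the identity on the orthogonal complement. Its spectrum lies in $[1-2\varepsilon,1+2\varepsilon]$.

The compression of $\hat\Sigma_j\oplus\hat\Sigma_j-Y$ to $\mathcal V_j\oplus\mathcal V_j$ has Hilbert-Schmidt norm at most $\sqrt2\alpha_j/(1-\varepsilon)$. What remains has rank at most $8d$. Lemma B.1 gives

$$\alpha_{2j}\le(1+\varepsilon)\Big(\frac{\sqrt2\,\alpha_j}{1-\varepsilon}+16\varepsilon\sqrt d\Big).$$

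Divide by $\sqrt{2j}$ and iterate. Since $\varepsilon_j=\sqrt j\,\varepsilon_1$ and the sum of the dyadic $\varepsilon_j$ is small,

$$\alpha:=\alpha_{2\ell}\lesssim\sqrt\ell\,\varepsilon_1(\sqrt m+\sqrt d\,\Lambda)\lesssim\sqrt\ell\,\eta.$$

In particular $\alpha\le1/8$.

*The last clipping.* We have shown that $\mathcal T^{-1}\hat\Sigma_{2\ell}\mathcal T^{-*}$ is $I+Z$ plus a matrix of rank at most $4d$, with $|Z|_{S_2}=\alpha$. By Theorem 2.2(2), the forms $\hat\Sigma_{2\ell}$ and $Q^\circ$ are within a factor $2$ on a subspace of codimension at most $12d$. The last clipping is therefore a change of rank $O(d)$.

Thus $M=\mathcal T^{-1}\hat\Sigma\mathcal T^{-*}$ differs from $I+Z$ by rank $O(d)$, and $\frac12\bar Q^\circ\preceq M\preceq2\bar Q^\circ$. By Theorem 2.2(1), the matrix $M^{-1}=(I+X)^*(I+X)$ is bounded. This proves the first bound in (2.4), and it gives

$$M^{-1}=I+Z'+L',\qquad|Z'|_{S_2}\le2\alpha,\quad\operatorname{rank}L'\lesssim d,\quad|L'|_{S_\infty}\lesssim1, \tag{2.6}$$

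where $Z'=(I+Z)^{-1}-I$.

*The Cholesky factor.* In terms of scalar diagonal entries,
$$|X|_{S_2}^2=\operatorname{tr}(M^{-1}-I)-2\sum_iX_{ii}.$$
The first $2dm$ coordinates contribute $O(dm)$.

Let $M'$ be the block of $M^{-1}$ on the remaining coordinates. Its determinant is the product of their $(1+X_{ii})^2$. Since $-x\le-\log(1+x)$, these coordinates contribute at most $\operatorname{tr}(M'-I)-\log\det M'$.

By (2.6) and Weyl's inequality, all but $O(d)$ eigenvalues of $M'$ together contribute $O(\alpha^2)$ to this expression. The others lie in $[\frac12N^{-cq},c]$ by Theorem 2.2(3), so each contributes $O(q\Lambda)$. Hence $|X|_{S_2}^2\lesssim\kappa$.

*Averaging.* By (2.6), $X+X^*=Z'+(L'-X^*X)$, and the bracket has nuclear norm $O(\kappa)$. Since $X$ is lower triangular, $|\operatorname{av}_kX|_{S_2}\le|\operatorname{av}_k(X+X^*)|_{S_2}$. Now (2.3), Lemma B.2 and (2.1) give

$$\|E^\flat\|_2^2\lesssim\frac{\alpha^2}\ell+\frac{T\kappa^2}{\ell^2}\lesssim\eta^2.$$

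Finally, $JQ^\circ J^*\preceq2I$. Applying Theorem 2.2(1) to the rows of $J$ gives $|(J^{(i)}\Phi)_k|_{S_2}\lesssim\sqrt m\,e^{k/\ell}$. So $|E_k|_{S_2}\lesssim\sqrt m\,e^{-k/(2T)}$, and the tail bound follows from $\ell\ge100T\Lambda$. ∎

### 2.4. Error control for the realization step

The next result is deterministic and needs no gap between singular values.

**Theorem 2.5.** *Suppose that (2.5) holds and that $\|\tilde E-E^\flat\|_P\le\xi$. Then the loop in Step 3 stops after $O(q\Lambda^2)$ rounds, $\hat d\le d_0$, and $\mathcal L_T(\hat\Phi,\Phi)\lesssim\eta^2$.*

*Proof.* Put $\Psi_0(z)=\Phi(\varrho z)^{-1}$, so that $\Psi_1=(I+E)\Psi_0$. By (2.5), $\|E\|_\infty\lesssim\sqrt\ell\,\eta$, which is small. Hence $\Psi_1$ is invertible on the closed disc.

*(a) The size of the envelope.* The loop is the relaxation method for linear inequalities [11]. Each half-space contains $E^\flat$. By (2.2), each round therefore reduces $\|\Delta-E^\flat\|_2^2$ by at least $m\xi^2/(2\Lambda)$. This bounds the number of rounds, and at termination

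$$\|\Delta-E^\flat\|_2\le\|E^\flat\|_2,\qquad\|\Delta-E^\flat\|_\infty\le\tfrac14,\qquad\|\Delta-E^\flat\|_P\le3\xi. \tag{2.7}$$

Let $E'=I-(I+E)^{-1}$ and $\mathcal G'=\Psi_1\ker\Gamma_{\Psi_0}$. The space $\mathcal G'$ has codimension $d_0$ in $\mathcal G$. For $\phi\in\mathcal G'$ we have $(I+E)^{-1}\phi\in\mathbb H^-$, that is,

$$\Pi_+\phi=\Pi_+E'\phi. \tag{2.8}$$

Every element of $\mathcal G$ vanishes at times $t\ge2\ell$. For the norm $\mathcal D^{1/2}$, the map $\phi\mapsto(E'\phi)|_{[1,2\ell)}$ has squared Hilbert-Schmidt norm

$$\sum_t\omega_t^{-1}\sum_{1\le s<2\ell}|E'_{s-t}|_{S_2}^2\le(3+\log\ell)\|E'\|_2^2\lesssim\Lambda\eta^2.$$

Consequently $\operatorname{rank}P\le d_0+c\Lambda\eta^2/\theta^2\lesssim q\Lambda$, and

$$\int\operatorname{tr}W=6\|\Delta\|_2^2+100\,\xi^2m\operatorname{rank}P\lesssim\eta^2. \tag{2.9}$$

*(b) The order.* We claim that every $\phi\in\mathcal G'$ satisfies

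$$\|\Pi_+\phi\|^2\le\int\phi^*W\phi+\gamma\mathcal D(\phi). \tag{2.10}$$

Let $f$ be the restriction of $\phi$ to $(-\ell,0]$. Then $\mathcal D(\phi)=\mathcal D(f)+\ell\|\phi-f\|^2$. Since $\tau\le2m\ell$,

$$\mathcal B(f)\le2\int\tau|\phi|^2+4m\mathcal D(\phi).$$

The filter $E''=E'-E^\flat=(E-E^\flat)-E^2(I+E)^{-1}$ satisfies $\|E''\|_2\lesssim\sqrt\ell\,\eta^2$ and $\|E''\|_\infty\lesssim\ell\eta^2$. Split $\phi$ into $f$ and $\phi-f$ and use (2.1) to get

$$\|E''\phi\|\le\big(\sqrt{2\Lambda}\,\|E''\|_2+\ell^{-1/2}\|E''\|_\infty\big)\mathcal D(\phi)^{1/2}\le\theta\,\mathcal D(\phi)^{1/2}.$$

The polynomial $E^\flat-\Delta$ has degree at most $\ell$, so it maps sequences supported on $t\le-\ell$ into $\mathbb H^-$. Thus (2.8) gives

$$\Pi_+\phi=(I-P)\Pi_+\phi+P\Delta\phi+P(E^\flat-\Delta)f+P(E^\flat-\Delta)\Pi_+\phi+PE''\phi.$$

The first term has norm at most $\theta\mathcal D(\phi)^{1/2}$ by the definition of $P$. Using (2.7) for the third and fourth terms, we obtain

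$$\tfrac34\|\Pi_+\phi\|\le\|\Delta\phi\|+3\sqrt2\,\xi\Big(\int\tau|\phi|^2\Big)^{1/2}+8\theta\,\mathcal D(\phi)^{1/2}.$$

Squaring proves (2.10).

For any $\phi=\Psi_1g$ with $g\in\mathbb H^-$, the definitions in Step 4 give

$$\|\mathcal H\Omega g\|^2=\|\Pi_+\phi\|^2+\gamma\ell\|\phi\|^2-\gamma\mathcal D(\phi),\qquad\|\Omega g\|^2=\int\phi^*W\phi+\gamma\ell\|\phi\|^2.$$

So (2.10) is equivalent to $\|\mathcal H\Omega g\|\le\|\Omega g\|$. Since $\Omega$ is a bijection of $\mathbb H^-$, the operator $\mathcal H$ is a contraction on a subspace of codimension $d_0$. Therefore $\hat d\le d_0$.

*(c) An invariant subspace.* Let

$$\mathcal M=\Big\{g\in\mathbb H^-:\ \sum_{k\ge0}A_1^kB_2\,g_{-k}=0\Big\}.$$

For $g\in\mathcal M$, the definition of $B_2$ gives $\Gamma_{G_1}\Omega g=0$. Hence $\|\mathcal H\Omega g\|\le\|\Omega g\|$, and (2.10) holds on $\Psi_1\mathcal M$.

The space $\mathcal M$ is invariant under $z^{-1}$ and has codimension $d'\le\hat d$. By the Beurling-Lax theorem, $\mathcal M=\Theta\mathbb H^-$, where $\Theta$ is a real rational inner function of $1/z$ of degree $d'$.

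Factor $(\Psi_1\Theta)^*(\Psi_1\Theta)=\Omega'^*\Omega'$ and put $U=\Psi_1\Theta\Omega'^{-1}$. Then $U$ is unitary on the circle, $U\mathbb H^-=\Psi_1\mathcal M$, and $\det U$ has winding number $-d'$. Therefore

$$\sum_t|U_t|_{S_2}^2=m,\qquad\sum_tt\,|U_t|_{S_2}^2=\int\operatorname{tr}\Big(U^{-1}z\frac{dU}{dz}\Big)=-d'.$$

Let $U_+=\sum_{1\le t<2\ell}U_tz^t$ be the part of $U$ with positive powers. By these two identities, the sum of $\mathcal D$ over the columns of $U$ is at most $m+d'+3\ell\|U_+\|_2^2$. Summing (2.10) over the columns yields

$$\|U_+\|_2^2\le\int\operatorname{tr}W+\gamma\big(m+d'+3\ell\|U_+\|_2^2\big).$$

Since $\gamma\ell\le1/6$ and $\gamma q\lesssim\eta^2$, (2.9) gives $\|U_+\|_2\lesssim\eta$. It follows that $\|U_+\|_\infty\le1/2$.

*(d) A good candidate in Step 5.* Write $[\cdot]_{<0}$, $[\cdot]_{\ge0}$ and $[\cdot]_{\ge1}$ for truncation to the indicated powers. On square summable filters with only positive powers, the map

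$$Y\mapsto U_++\big[[YU_+^*]_{<0}\,U\big]_{\ge1}$$

is a contraction with constant $1/2$. Its fixed point satisfies $\|Y\|_2\le2\|U_+\|_2$.

Put $Y'=[YU^*]_{\ge0}$. Since $[YU^*]_{<0}=[YU_+^*]_{<0}$,

$$(I-Y')U=U-Y+[YU_+^*]_{<0}\,U,$$

which has no positive powers.

Thus the causal filter $\Psi^\circ=(I-Y')\Psi_1$ satisfies $\sum_{k\ge0}\Psi^\circ_{k+1}g_{-k}=0$ for all $g\in\mathcal M$. This linear map of $g$ therefore factors through $g\mapsto\sum A_1^kB_2g_{-k}$. So $\Psi^\circ_{k+1}=C'A_1^kB_2$ for some matrix $C'$, and $\Psi^\circ$ is a candidate in Step 5. Hence

$$\|\Psi_2\Psi_1^{-1}-I\|_2\le\|Y'\|_2\lesssim\eta.$$

Finally,
$$\mathcal L_T(\hat\Phi,\Phi)^{1/2}=\|\Psi_2\Psi_1^{-1}(I+E)-I\|_2\lesssim\eta.$$
The constant term of this bound also shows that $D_2$ is invertible. ∎

### 2.5. Non-asymptotic guarantees for Algorithm 1

**Theorem 2.6.** *Consider any system (1.1) satisfying Assumption 1.1, and assume (1.7). With probability at least $1-\delta$, Algorithm 1 returns a realization of dimension $\hat d\le d_0$ such that*

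$$\mathcal L_T(\hat\Phi,\Phi)\le c\,\frac{(d+m)\,m\,\log^3(N/\delta)}N,\qquad\mathrm{KL}_T(\Phi,\hat\Phi)\le c\,T\,\frac{(d+m)\,m\,\log^3(N/\delta)}N.$$

*Moreover, $\hat\Phi$ has no poles or zeros in the disc $|z|\le e^{-2/T}$.*

*Proof.* The first claims follow from Theorems 2.3, 2.4 and 2.5 and from (1.5). On the stated disc, Cauchy-Schwarz gives

$$|F(z)|_{S_2}\le\sqrt{2T\mathcal L_T}\le1/8. \tag{2.11}$$

Since $\hat\Phi=\Phi(I+F)^{-1}$, the last claim follows. ∎

By Pinsker's inequality, $\tilde O(Tqm/\epsilon^2+Tq^{12})$ samples suffice to learn $\mathbb P_\Phi^T$ to total variation $\epsilon$. The next result, proved in Appendix C, shows that the rate of Theorem 2.6 is optimal up to logarithms, even among estimators of unrestricted order and running time.

**Theorem 2.7.** *Let $d\ge1$, $T\ge2d$ and $N\ge q^3$. For every estimator $\hat\Phi$ there is a stable system (1.1) of dimension $d$ for which, with probability at least $1/4$,*
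$$\mathrm{KL}_T(\Phi,\hat\Phi)\ge c\,T\,(d+m)m/N.$$

Because $\hat\Phi$ has order at most $d_0$, it is itself an admissible alternative in a two-point lower bound. This gives a guarantee at each individual system.

Let $\vartheta$ be any functional of a model, with values in a metric space. Examples are the order, the poles, the similarity class of a minimal realization, and a controller designed from the model. Define

$$\mathfrak m_T(\Phi)=\sup\big\{\operatorname{dist}(\vartheta(\Phi'),\vartheta(\Phi)):\ \deg\Phi'\le d_0,\ \mathrm{KL}_T(\Phi,\Phi')\le1/8\big\},$$

where $\Phi'$ ranges over rational filters with no poles or zeros in $|z|\le e^{-2/T}$.

**Corollary 2.1.** *Let $\rho(A)\le1$.*

1. *On the event of Theorem 2.6, $\operatorname{dist}(\vartheta(\hat\Phi),\vartheta(\Phi))\le\mathfrak m_T(\Phi)$ for all functionals $\vartheta$ simultaneously.*
2. *For each $\epsilon<\mathfrak m_T(\Phi)$ there is such a $\Phi'$ for which every estimator based on $T$ observations errs by at least $\epsilon/2$, with probability at least $3/8$, under $\mathbb P^T_\Phi$ or under $\mathbb P^T_{\Phi'}$.*

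*Proof.* By (1.7), $\mathrm{KL}_T(\Phi,\hat\Phi)\le1/8$, so $\hat\Phi$ takes part in the supremum. For the second claim, the two laws are within $1/4$ in total variation, and Le Cam's two-point argument applies. ∎

Thus the accuracy that any procedure can guarantee near $\Phi$ from $T$ samples is attained, up to a factor $2$, by Algorithm 1 from $T\cdot\mathrm{poly}(q,\Lambda)$ samples. Ill conditioning harms the algorithm only as far as it harms every estimator.

For the order, Theorem 2.6 gives $\hat d=d_0$ as soon as every model of lower order is at divergence $\mathrm{KL}_T>cT\eta^2$ from $\Phi$.

We now return to (1.2). Let $H$ be the factor that Lemma 1.1 assigns to the output $y$ when $u=0$. Partition $\hat\Psi=\hat\Phi^{-1}$ and $\hat{\mathcal S}(z)=\hat\Phi(z)\hat\Phi(1/z)^\top$ according to $(u,y)$.

**Corollary 2.2.** *For system (1.2), the following hold on the event of Theorem 2.6.*

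1. *If $\rho(A_0)\le1$, then $\hat G=-\hat\Psi_{22}^{-1}\hat\Psi_{21}$ has order at most $d_0$, and*
$$\sigma_u^2\sum_{k<T}\big|(H^{-1}(\hat G-G))_k\big|_{S_2}^2\lesssim\eta^2.$$
2. *For arbitrary $A_0$, the function $\check G=\hat{\mathcal S}_{21}\hat{\mathcal S}_{11}^{-1}$ has degree at most $2d_0$. There is a subset $\mathcal E$ of the circle, of measure $O(d^2m^2/T)$, such that*
$$\sigma_u^2\int_{\mathcal E^c}\big|H^{-1}(\check G-G)\big|_{S_2}^2\lesssim\eta^2.$$

For stable $A_0$, part 1 bounds the squared error on the first $T$ Markov parameters by $c\|H\|_\infty^2\eta^2/\sigma_u^2$. This has no factor $T$, in contrast with the bound of [5] recalled in Section 1.2.

*Proof.* A quotient of two blocks in the same block row or column has degree at most that of the whole matrix. This gives the degree bounds. On the circle, $\mathcal S=\Phi_\triangle\Phi_\triangle^*$, where

$$\Phi_\triangle=\begin{pmatrix}\sigma_uI&0\\ \sigma_uG&H\end{pmatrix}.$$

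If $\rho(A_0)\le1$, uniqueness in Lemma 1.1 gives $\Phi=\Phi_\triangle$. Then $\sigma_uH^{-1}(G-\hat G)=(I+F_{22})^{-1}F_{21}$. Since $|\mathcal T_T(F)|_{S_\infty}\lesssim\sqrt T\eta$ is small, part 1 follows.

For part 2, each nonzero entry of $F$ is a ratio of polynomials of degree at most $2d$. Let $\mathcal E$ consist of the points of the circle within $16d/T$ of a root of one of these polynomials. There are at most $4dm^2$ roots, which bounds the measure of $\mathcal E$.

For $z\notin\mathcal E$, compare the linear factors at $z$ and at $\varrho^2z$, two points at distance at most $2/T$. This gives $|F(z)|_{S_2}\le2|F(\varrho^2z)|_{S_2}$. Hence $\int_{\mathcal E^c}|F|^2_{S_2}\le4\mathcal L_T$, and $|F|_{S_2}\le1/4$ on $\mathcal E^c$ by (2.11).

At almost every such $z$, the matrix $M=\Phi_\triangle^{-1}\hat{\mathcal S}\Phi_\triangle^{-*}$ is unitarily similar to $(I+F)^{-1}(I+F)^{-*}$. Therefore $\sigma_uH^{-1}(\check G-G)=M_{21}M_{11}^{-1}$ has Hilbert-Schmidt norm $O(|F(z)|_{S_2})$. ∎

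We have not optimized the exponent in (1.7). For explosive systems our guarantees concern the spectrum and the frequency response, and not the law of the trajectory.

**Open Problem 2.1.** Can (1.7) be weakened to $N\ge Tqm\,\mathrm{polylog}(N/\delta)$? Can the degree $2d_0$ in Corollary 2.2 be reduced to $d_0$?

## Appendix A: Proofs of the probabilistic results

We use the Hanson-Wright inequality [17]. For a standard Gaussian vector $g$ and $s\ge1$, with probability at least $1-e^{-s}$,
$$|g^*Yg-\operatorname{tr}Y|\lesssim\sqrt s\,|Y|_{S_2}+s\,|Y|_{S_\infty}.$$

*Proof of Theorem 2.1.* Index the $n''=n'+j-1$ vectors cyclically, and add the $j-1$ windows that wrap around. The resulting sum is block Toeplitz with symbol
$$\sigma(z)=\sum_{|l|<j}z^l\sum_te_{t+l}e_t^*.$$
Its distance to $n''I$ is at most $\|\sigma-n''I\|_\infty$.

Fix $z$ and a unit vector $a\in\mathbb C^k$. The quadratic form $a^*\sigma(z)a$ has mean $n''$. Its matrix has operator norm at most $2j$ and squared Hilbert-Schmidt norm at most $2jn''$.

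Apply Hanson-Wright on a net of $e^{O(k)}$ vectors $a$ and $O(j)$ points $z$. These points suffice by Bernstein's inequality for trigonometric polynomials. We get $\|\sigma-n''I\|_\infty\lesssim n'(\sqrt x+x)$.

The added windows form a Hankel matrix in at most $2j$ independent vectors. Its norm is at most the supremum of the corresponding Gaussian polynomial. The same net bounds its square by $O(n'x)$. ∎

*Proof of Theorem 2.2.* Use (1.3) with $t_0=0$. Put $\beta=1-1/(q\ell)$, $h=\lceil q\ell\Lambda\rceil$ and $k_b=2dh$. Apply Theorem 2.1 to the white noise $(e_t,e_{t+2n})$ twice: to $n$ windows of length $2\ell$, and to $n-k_b$ windows of length $2\ell+k_b$. By (2.1), with probability $1-\delta/4$ both sample covariances are within $1/8$ of $I$. The rest of the proof is deterministic.

*Part 1.* For $|\lambda|\le1$ consider the polynomial

$$b_\lambda(z)=\frac{1-\lambda z}{1-\beta\lambda z}\,\big(1-(\beta\lambda z)^h\big).$$

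For $|w|\le1$ we have $|1-w|/|1-\beta w|\le2/(1+\beta)$. For $|w|\le e^{-1/\ell}$ we have $|1-\beta w|/|1-w|\le1+(1-\beta)\ell$. Also $\beta^h\le1/N$. Hence $|b_\lambda|\le(1+1/q)^2$ on the closed unit disc, and $|b_\lambda|\ge(1+1/q)^{-2}$ on $|z|\le e^{-1/\ell}$.

Let $b^\circ$ be the product of the $b_\lambda$ over the eigenvalues of $A_\sharp$ and of $A_u^{-1}$, with multiplicity. There are at most $2d$ factors. So $|b^\circ|\le e^4$ on the unit disc and $|b^\circ|\ge e^{-4}$ on the smaller disc.

Let $b$ be the same product, with $b_\lambda(z)$ replaced by $z^hb_\lambda(1/z)$ for the eigenvalues of $A_u^{-1}$. Then $|b|=|b^\circ|$ on the circle, and $b$ is divisible by $\det(I-zA_\sharp)\det(I-zA_u)$. By the Cayley-Hamilton theorem, $b\Phi$ and $b^\circ\Phi$ are polynomials of degree at most $k_b$, and
$$(b\zeta)_t=(b\Phi e)_t\qquad(t\ge k_b).$$

Take row polynomials $v,v'$ of degree less than $2\ell$. Put $\psi_t=(v\zeta)_t+(v'\zeta)_{t+2n}$ for $2\ell-1\le t<n+2\ell-1$. Then $vQ^\circ v^*$ is the minimum over $v'$ of $\frac1n\sum\psi_t^2$.

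Sum over the $n-k_b$ times at which $b\psi$ involves only these values of $\psi$. We get

$$e^8\sum\psi_t^2\ \ge\ \sum(b\psi)_t^2\ \ge\ \tfrac78(n-k_b)\big(\|bv\Phi\|_2^2+\|bv'\Phi\|_2^2\big).$$

Passing to the circle of radius $e^{-1/\ell}$ gives

$$\|bv\Phi\|_2^2=\|b^\circ v\Phi\|_2^2\ge e^{-8}\sum_{k\ge0}e^{-2k/\ell}|(v\Phi)_k|^2.$$

This proves the inequality. The remaining claims follow because $v\mathcal T$ lists the first $2\ell$ coefficients of $v\Phi$, and because $Q_{2\ell}\succeq Q^\circ$. The same argument shows that the joint sample covariance of the two windows is positive definite.

*Part 2.* Multiply both windows by $\mathcal T^{-1}$. By (1.6), their joint sample covariance differs from that of the two windows of $e$ by rank at most $8d$. Inversion preserves the rank of a difference, and passing to a principal block does not increase it. The two Schur complements therefore differ by rank at most $8d$. Take $R^\circ$ to be the one formed from $e$.

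*Part 3.* Let $\bar a(z)=\det(I-z\bar A)$. The filter $\bar a\Phi^{-1}$ is a polynomial of degree at most $d$. By (1.3) and Cayley-Hamilton, for $t\ge d$,

$$\pi_t:=(\bar a\Phi^{-1}\zeta)_t=(\bar ae)_t+C'A_u^t\chi$$

for a fixed matrix $C'$.

Let $\sum_{k<d}r_kx^k$ be the remainder of $x^{2n}$ modulo the characteristic polynomial of $A_u^{-1}$. The roots of that polynomial lie in the unit disc, so Newton's interpolation formula gives
$$\sum_k|r_k|\le\sum_{k<d}\binom{2n}k2^k\le(4n)^d.$$
In $\pi'_t=\pi_t-\sum_kr_k\pi_{t+2n-k}$ the terms involving $\chi$ cancel.

Apply $\mathcal T_{2\ell-2d}(\bar aI)^{-1}$ to the vector $(\pi'_{t+i})_{2d\le i<2\ell}$. The result has two descriptions.

- It is the trailing part of $\mathcal T^{-1}\zeta_t^{(2\ell)}$, plus a fixed linear function of the first $2d$ blocks of that vector and of $\zeta^{(2\ell)}_{t+2n}$.
- It is a fixed linear function of the two windows of $e$, of norm at most $(2\ell)^d2^d(1+(4n)^d)$. Here we use $\rho(\bar A)\le1$.

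By the first description, its sample covariance dominates the Schur complement in question. By the second, that covariance is at most $N^{cq}I$. ∎

*Proof of Theorem 2.3.* Use (1.3) with $t_0=4n$, so that $e$ is independent of $X$ and $P$. Let $I+\Xi$ be the sample covariance of $(e_t^{(2\ell)})_{4n\le t<5n}$. By Theorem 2.1 we may assume $|\Xi|_{S_\infty}\le1$.

*Linearization.* By (1.6), $JQ'J^*$ differs from $(I+X)(I+\Xi)(I+X)^*$ by rank at most $4d$. By (2.4), the latter matrix is bounded by an absolute constant, which we take as $c_2$. Lemma B.1 and (2.4) give

$$\operatorname{clip}_{[0,c_2]}(JQ'J^*)=I+X+X^*+\Xi+(X\Xi+\Xi X^*)+Y_0,\qquad|Y_0|_{S_1}\lesssim\kappa.$$

Each entry of $\operatorname{av}_k(X\Xi)$ or $\operatorname{av}_k(\Xi X^*)$ has the form $\ell^{-1}\langle Y,\Xi\rangle$, with $|Y|_{S_2}\le|X|_{S_2}$. The variable $\langle Y,\Xi\rangle$ is a centred quadratic form in $e$. Its matrix is an average of $n$ shifted copies of $Y$, at most $2\ell$ of which meet at any entry. The squared Hilbert-Schmidt norm of that matrix is therefore at most $2\ell|Y|_{S_2}^2/n$.

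By Hanson-Wright and a union bound, for all $k\le\ell$,

$$|\operatorname{av}_k(X\Xi+\Xi X^*)|_{S_2}\lesssim\frac{m\Lambda}\ell\sqrt{\frac{\ell\kappa}N}\le\frac\kappa\ell.$$

Put $\mathsf n=\sum_{k=1}^\ell\varrho^k\operatorname{av}_k(\Xi)z^k$. By Lemma B.2 and (2.3),
$$\|\tilde E-(E^\flat-E_0)-\mathsf n\|_2\lesssim\sqrt T\,\kappa/\ell\le N^{-1/2}.$$
A constant filter has $\|\cdot\|_P$ equal to zero. In view of (2.2), it remains to prove $\|\mathsf n\|_P\lesssim\Lambda/\sqrt N$.

*The noise term.* For $1\le k\le\ell$ we have $\operatorname{av}_k(\Xi)=\sum_ta_te_te_{t-k}^*$, with weights $0\le a_t\le1/n$ supported on $n+\ell-1$ consecutive times.

By the decoupling theorem of [3], the tail of a norm of $\sum_{s\ne t}h_{st}(e_s,e_t)$ at level $x$ is at most $c$ times that of $\sum_{s\ne t}h_{st}(e'_s,e_t)$ at level $x/c$. Here $e'$ is an independent copy of $e$. We may therefore replace the first factor $e_t$ by $e'_t$.

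Given $e$, the coefficients of $\mathsf n$ are now jointly Gaussian. By Theorem 2.1, their covariance is at most $(4/n)I$ outside an event of probability $\delta/N$. Parseval's identity then gives

$$\mathbb E\langle v,\mathsf nf\rangle^2\le\frac4n\int|v|^2|f|^2. \tag{A.1}$$

Let $\mathcal Y$ be the Gaussian matrix of $f\mapsto P\mathsf nf$, with the inner product $\mathcal B$ on its domain. Summing (A.1) over the basis $(v_i)$ gives $\mathbb E\,\mathcal Y^*\mathcal Y\preceq(4/n)I$.

Next use $\mathcal B\ge m\mathcal D$, and apply (A.1) to the $m\ell$ coordinate sequences $f$. For a unit vector $v$ this gives

$$\mathbb E|\mathcal Y^*v|^2\le\frac4n\sum_{-\ell<t\le0}\frac{m}{m\,\omega_t}\le\frac{8\Lambda}n.$$

A centred Gaussian $k_1\times k_2$ matrix satisfies
$$\mathbb P(|\mathcal Y|_{S_\infty}\ge x)\le(k_1+k_2)e^{-x^2/(2\sigma^2)},$$
where $\sigma^2$ is the larger of the norms of $\mathbb E\mathcal Y^*\mathcal Y$ and $\mathbb E\mathcal Y\mathcal Y^*$ [22]. Here $k_1+k_2\le N$ and $\sigma^2\le8\Lambda/n$. So $\|\mathsf n\|_P\lesssim\Lambda/\sqrt N$. The constants can be chosen so that the exceptional events have total probability at most $\delta/2$. ∎

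## Appendix B: Deterministic estimates

**Lemma B.1.** *Let $Y,Z,L$ be symmetric, with $\operatorname{rank}L\le k$ and with the spectrum of $Y$ in a closed interval $\mathcal I$ of length $a$. Then $\operatorname{clip}_{\mathcal I}(Y+L)-Y$ has rank at most $2k$ and operator norm at most $a$. Moreover,*
$$|\operatorname{clip}_{\mathcal I}(Y+L+Z)-Y|_{S_2}\le|Z|_{S_2}+a\sqrt{2k}.$$

*Proof.* The number of eigenvalues of $Y+L$ above $\mathcal I$ is at most the number of positive eigenvalues of $L$. The same holds below $\mathcal I$ with the negative ones. So clipping changes $Y+L$ by rank at most $k$, which gives the rank bound.

The norm bound holds because both matrices have spectrum in $\mathcal I$. Finally, clipping is the Euclidean projection onto a closed convex set, so it is $1$-Lipschitz for $|\cdot|_{S_2}$. ∎

**Lemma B.2.** *For every $Y$, we have $\sum_k|\operatorname{av}_kY|_{S_2}^2\le|Y|_{S_2}^2/\ell$ and $|\operatorname{av}_kY|_{S_2}\le|Y|_{S_1}/\ell$.*

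*Proof.* The first bound is Cauchy-Schwarz along each diagonal. For the second, $\langle\operatorname{av}_kY,M\rangle=\ell^{-1}\langle Y,\mathsf S\otimes M\rangle$, where $\mathsf S$ is a partial shift. We have $|\mathsf S\otimes M|_{S_\infty}\le|M|_{S_2}$, and trace duality concludes. ∎

## Appendix C: Proofs of the remaining results

*Proof of Lemma 1.1.* If $\Phi_1$ and $\Phi_2$ both qualify, then $\Phi_1^{-1}\Phi_2$ is a rational inner function with an analytic inverse. It is therefore constant, and the normalization at $0$ makes it $I$. We now prove existence.

*Reflecting the explosive modes.* Split the state as $(x^s,x^u)$ according to $A=A_s\oplus A_u$. The stationary sequence
$$\tilde x_t=-\sum_{k\ge0}A_u^{-k-1}B_u\nu_{t+k}$$
obeys the same recursion as $x^u_t$. Hence $x_t^u=\tilde x_t+A_u^t\chi$ for some $\chi$.

The support of $\tilde x_t$ is invariant under $A_u^{-1}$. Choose coordinates on it in which $\tilde x_t$ is standard. Then $\tilde x_t=O_{11}\tilde x_{t+1}+O_{12}\nu_t$, where $O_{11}$ is a restriction of $A_u^{-1}$.

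Since $\nu_t$ is independent of $\tilde x_{t+1}$, the rows of $[O_{11}\ O_{12}]$ are orthonormal. Complete them to an orthogonal matrix $O$, and define $\nu'_t$ by $(\tilde x_t,\nu'_t)=O(\tilde x_{t+1},\nu_t)$. Composing these orthogonal maps backwards in time shows that $\nu'$ is standard white noise. Moreover,

$$\tilde x_{t+1}=O_{11}^*\tilde x_t+O_{21}^*\nu'_t,\qquad\nu_t=O_{12}^*\tilde x_t+O_{22}^*\nu'_t.$$

Thus $\zeta_t-C_uA_u^t\chi$ follows a model (1.1) driven by $\nu'$. Its state is $(x^s,\tilde x)$, and its transition matrix is block triangular with spectral radius at most $1$. It satisfies Assumption 1.1 because $|\det O_{22}|=|\det O_{11}|\ne0$. Its spectrum is still $\mathcal S$, because the filter from $\nu'$ to $\nu$ has an orthogonal realization and is unitary on the circle.

*Innovations.* Remove the unobservable part of this model and call the result $(A,B,C,D)$ again. By [4], detectability and $DD^*\succ0$ guarantee a strong solution $\Pi\succeq0$ of the Riccati equation. Correlation between the two noises is removed by the usual output injection, which preserves detectability. Explicitly,

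$$D_\sharp D_\sharp^*=C\Pi C^*+DD^*,\quad KD_\sharp^*=A\Pi C^*+BD^*,\quad\Pi=A\Pi A^*+BB^*-KK^*,$$

and $\rho(A-KD_\sharp^{-1}C)\le1$. Take $D_\sharp$ to be the Cholesky factor and $(A_\sharp,C_\sharp)=(A,C)$. These equations give the standard identity $\Phi\Phi^*=\mathcal S$.

Draw $\check x_{t_0}\sim\mathcal N(0,\Pi)$ independently of everything else, and set

$$e_t=D_\sharp^{-1}(C\check x_t+D\nu'_t),\qquad\check x_{t+1}=A\check x_t+B\nu'_t-Ke_t.$$

By induction, $e_t$ is standard, and $\check x_{t+1}\sim\mathcal N(0,\Pi)$ is independent of $e_{t_0},\dots,e_t$. So $e$ is white. It is a function of $\check x_{t_0}$ and $(\nu_t)_{t\ge t_0}$, and is therefore independent of the earlier data. Finally, $\hat x_t=x_t-\check x_t$ satisfies (1.3). ∎

*Proof of Theorem 2.7.* Let $m'=\min(m,d)$, $k_0=\lfloor d/m'\rfloor$ and $a=1/(50\sqrt N)$. Consider the filters
$$\Psi=I+\sum_{k=0}^{k_0}\Theta_kz^k,$$
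where $\Theta_0$ is lower triangular and the other $\Theta_k$ are supported on their first $m'$ columns. Let each free entry be $\pm a$.

The number $n_*$ of free entries lies between $qm/2$ and $qm$. We have $\deg\Psi\le k_0m'\le d$ and $\|\Psi-I\|_\infty\le1/4$. So $\Phi=\Psi^{-1}$, started at rest, is a stable system of dimension $d$.

By (1.5), changing one sign changes the law of the data by at most $36Na^2$ in divergence, hence by less than $0.1$ in total variation. By Assouad's lemma, for any estimator of the signs there is a choice of signs for which the expected number of errors is at least $0.45n_*$. For that choice there are at least $n_*/4$ errors with probability at least $1/4$.

Given an estimator $\hat\Phi$, multiply it on the right by an orthogonal matrix so that $\hat\Phi(0)$ is lower triangular with positive diagonal. This does not change its law. Estimate the signs by those of the coefficients of $\hat\Psi=\hat\Phi^{-1}$.

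The last term in (1.5) is now nonnegative, and $\hat\Psi-\Psi=F\Psi$. On the event above,

$$2\,\mathrm{KL}_T(\Phi,\hat\Phi)\ge\frac{16}{25}\,|\mathcal T_T(\hat\Psi-\Psi)|_{S_2}^2\ge\frac{16}{25}\cdot\frac T2\cdot\frac{a^2n_*}4\gtrsim\frac{Tqm}N.\qquad∎$$
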